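# Response-Supervised Learning of Ising Mixtures in Polynomial Time, without Separation or Correlation Decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Data from a heterogeneous population are naturally described by a mixture of graphical models, with one network per subgroup. For binary data, polynomial-time learning is well understood when there is one network and no subgroups, and when there are subgroups and no networks. Results covering both have needed a known graph, an isolated variable, or nondegenerate parameters. We remove these conditions. For every fixed $K$ and $\Delta$, any mixture of $K$ Ising models on $p$ variables, with degree at most $\Delta$ and bounded interactions, can be properly learned to total variation error $\varepsilon$ in time polynomial in $p$ and $1/\varepsilon$. The graphs are unknown and may differ. The components may overlap arbitrarily and may be at low temperature. The same holds for Markov random fields with higher-order interactions. The method treats a few variables as responses and uses their regression residuals to cancel unwanted subgroups. If every two components differ at more than a fixed number of sites, all $K$ signed networks are recovered from $O(\log p)$ observations.

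*Keywords:* Finite mixture model; Heterogeneous network estimation; Ising model; Markov random field; Pseudolikelihood.

## 1 Introduction

Dependence among binary measurements has two common sources: direct interactions, and membership in an unobserved subgroup. Provable algorithms have mostly treated the two separately (Table 1). A single bounded-degree Markov random field can be learned in polynomial time at any fixed temperature (Abbeel et al., 2006; Bresler et al., 2013; Bresler, 2015; Klivans and Meka, 2017). A mixture of $K$ product distributions can be learned in polynomial time for fixed $K$, with no separation condition (Feldman et al., 2008; Chen and Moitra, 2019).

**Table 1.** Guarantees for discrete networks and subgroups.

| Setting | Work | Main restriction |
|---|---|---|
| a. Network only | Bresler (2015); Klivans and Meka (2017) | $K=1$ |
| b. Subgroups only | Feldman et al. (2008); Chen and Moitra (2019) | No edges |
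| c. Both | Anandkumar et al. (2012) | Isolated variable, sparse separators, rank conditions |
| d. Both | Gordon et al. (2023) | Known common graph, separated parameters |
| e. Both | Mazaheri et al. (2023) | Common graph, generic parameters |
| f. Both | This paper | Bounded degree and interaction strength |

For continuous data, the combined problem is solved for fixed $K$ by the theorem of Moitra and Valiant (2010) on Gaussian mixtures. Mixtures of linear regressions with Gaussian covariates can now be learned in time polynomial in $K$ as well (Diakonikolas and Kane, 2025; Cao et al., 2026). These methods use explicit Gaussian moments and marginals. Ising models have neither, and at low temperature even approximating the normalizing constant is NP-hard (Sly and Sun, 2014).

Mixtures of discrete graphical models have been studied since Meilă and Jordan (2000), who fitted mixtures of trees by EM. The closest guarantees are rows c–e of Table 1. They condition on separating sets or Markov boundaries to obtain a mixture of product distributions, which they then identify under a rank, separation or genericity condition. This leaves open whether the theorems in rows a and b have a common extension to arbitrary mixtures of sparse networks. We know of no such result even for $K=2$.

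Our setting is motivated by the work of Qin et al. (2024) on mixtures of Gaussian networks. There, an outcome whose regression on the other variables differs between subgroups helps to identify the subgroups, and similar networks share information. In a Markov random field, every variable is an outcome with a sparse, subgroup-specific regression. We show that a few of them can always supervise the rest. For any target subgroup, their residuals cancel some of the other subgroups exactly. Those that remain agree with the target outside a bounded set of sites, so they can be pooled with it.

This dichotomy gives a polynomial-size list of candidate networks. It also lets us choose among candidates whose likelihoods cannot be computed. Together these steps answer the question above.

Three ideas are borrowed. Conditioning on Markov boundaries is as in Anandkumar et al. (2012) and Gordon et al. (2023). Enumerating a few parameters and solving for the rest follows Feldman et al. (2008). Cancelling components one factor at a time goes back to Prony's method, and was used for Gaussian mixtures by Liu and Moitra (2021).

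## 2 Methods

### 2.1 Mixture modeling

Let $x\in\{-1,1\}^p$ and $\chi_T(x)=\prod_{a\in T}x_a$. A Hamiltonian $H=\sum_{T\ne\emptyset}\theta_T\chi_T$ defines the distribution $P_H\propto e^H$. Two sites are neighbors if they share a monomial with nonzero coefficient. The local field at site $a$ is $h_a=\sum_{T\ni a}\theta_T\chi_{T\setminus\{a\}}$, so that
$$E_H[x_a\mid x_{-a}]=\tanh h_a(x).$$

Let $\mathcal H=\mathcal H(\Delta,\lambda)$ be the class of Hamiltonians in which every site $a$ has at most $\Delta$ neighbors, lies in at most $\Delta$ monomials, and satisfies $\sum_{T\ni a}|\theta_T|\le\lambda$. It includes the Ising models of maximum degree $\Delta-1$ with this bound on their coefficients. We observe $n$ independent draws from
$$P=\sum_{k=1}^K\pi_kP_{H_k},\qquad H_k\in\mathcal H,\quad \pi_k\ge0,\quad \sum_k\pi_k=1. \tag{1}$$
The bounds $K\ge2$, $\Delta\ge1$ and $\lambda\ge1$ are known. Empirical averages are written $\hat E$. Throughout,
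$$\Lambda=2e^{2\lambda},\qquad B=1+4K^2\Delta^2,\qquad M=4K^2B,\qquad \alpha(\tau)=\Big(\frac{\tau}{4^K\Lambda}\Big)^{2K}.$$
Two Hamiltonians are compared at site $a$ by $d_a(H,H')=\max_x|h_a(x)-h'_a(x)|$.

### 2.2 Supervision by response variables

For sets $A\subseteq U$ of sites and a configuration $\sigma$ on $U\setminus A$, a *supervising weight* is a function
$$\varphi(x)=I\{x_{U\setminus A}=\sigma\}\prod_{a\in A}s_a(x_a-m_a),\qquad s_a\in\{-1,1\},\quad |m_a|\le1. \tag{2}$$
The sites in $A$ are the responses. Suppose that they are pairwise nonadjacent and that their neighbors lie in $U$. Within each subgroup they are then independent given the other sites. If $m_a$ is the conditional mean of $x_a$ in subgroup $l$, weighting by $\varphi$ removes that subgroup. The weight takes both signs, but Lemma 1 shows that it can be chosen so that every surviving subgroup has a positive coefficient.

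### 2.3 Candidate networks

Given an accuracy $\rho\le1$ and a weight threshold $\omega\le1$, set
$$\tau=\frac{\rho}{8\Delta\Lambda^{\Delta+1}},\qquad Z_0=\frac{\omega\,\alpha(\tau)}{\Lambda^{M}},\qquad \zeta=\frac{Z_0\tau^2}{8K2^K}.$$
Let $\mathcal R_b$ be the set of multilinear polynomials in at most $\Delta$ variables other than $x_b$, with at most $\Delta$ monomials, whose coefficients are multiples of $\tau/\Delta$ and have absolute sum at most $\lambda$.

For every weight (2) with $|U|\le M$, $|A|\le K$ and all $m_a\in\zeta\mathbb Z$, do the following.

1. For each $b\notin U$, let $\hat u_b$ minimize $\hat E[\varphi(x)(x_b-\tanh u(x))^2]$ over those $u\in\mathcal R_b$ that involve no site of $U$.
2. Enumerate all sets $V\supseteq U$ with $|V|\le M(\Delta+1)$, and all choices of $u_b\in\mathcal R_b$ for $b\in V$. For $b\notin V$ put $u_b=\hat u_b$.
3. For each such choice, let $\tilde\theta_T$ be the coefficient of $\chi_{T\setminus\{b\}}$ in $u_b$, where $b=\min T$. Soft-threshold every $\tilde\theta_T$ at level $\rho/(2\Delta)$. Keep the resulting Hamiltonian if it lies in $\mathcal H$.

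The Hamiltonians kept form the list $\mathcal L(\rho,\omega)$.

### 2.4 Selection and mixing proportions

For a positive function $F$, let $m_{F,a}(x)$ be the conditional mean of $x_a$ given $x_{-a}$ under the distribution proportional to $F$. It depends on only two values of $F$. We use the squared-error form of pseudolikelihood (Besag, 1975; Hyvärinen, 2007),
$$\ell(F;x)=\sum_{a=1}^p\big(x_a-m_{F,a}(x)\big)^2 .$$
For a target error $\varepsilon$, set
$$\tau_0=\frac{\varepsilon}{32Kp\Lambda^M},\qquad \eta=\frac{\varepsilon\,\alpha(\tau_0)}{32K4^K\Lambda^{5M}},\qquad \rho=\omega=\frac{\eta^2}{52Kp^2}. \tag{3}$$
Let $\mathcal F$ consist of all sums $F=\sum_lf_l$ of between one and $K$ terms $f_l=\exp(c_l+\hat H_l)$. Here $\hat H_l\in\mathcal L(\rho,\omega)$, $c_l\in\rho\mathbb Z$ and $|c_l|\le p(\lambda+1)+\log(1/\omega)$.

Using fresh observations, choose $F\in\mathcal F$ minimizing $\hat E\,\ell(F;x)$, and output
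$$\hat P=\sum_l\hat\pi_lP_{\hat H_l},\qquad \hat\pi_l=\hat E\big[f_l(x)/F(x)\big]. \tag{4}$$
The proportions are average posterior probabilities, as in one EM step. No normalizing constant is computed.

### 2.5 Network estimation from few observations

When the aim is to recover the networks, we use a local criterion instead. For a tuple $(\hat H_1,\dots,\hat H_K)$ from the list, call distinct sites $a_1,\dots,a_K$ *admissible* if no two are neighbors in any $\hat H_l$. The score of the tuple is
$$\max\Big|\hat E\Big[I\{x_V=z\}\prod_{l=1}^K\big(x_{a_l}-\tanh\hat h_{l,a_l}(x)\big)\Big]\Big|. \tag{5}$$
The maximum is over admissible sequences, sets $V$ of at most $M$ other sites, and configurations $z$. It is zero if no sequence is admissible. We compute the scores on fresh observations and output a tuple of smallest score.

## 3 Theoretical properties

Let $0<\varepsilon,\delta\le1/2$. Running times count arithmetic operations and evaluations of elementary functions. Constants in $O(\cdot)$ are absolute, and $M=O(K^4\Delta^2)$.

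**Theorem 1.** *For every mixture (1), the estimator (4) uses*
$$n=(p/\varepsilon)^{O(K^2)}\,\Lambda^{O(K^2M)}\log(1/\delta)$$
*observations and time $(p\Lambda/\varepsilon)^{\mathrm{poly}(K,\Delta)}\log(1/\delta)$. It is a mixture of at most $K$ models from $\mathcal H$, and with probability at least $1-\delta$,*
$$d_{\mathrm{TV}}(\hat P,P)\le\varepsilon .$$

**Theorem 2.** *Suppose that all $\pi_k\ge\omega$. Suppose also that, for all $k\ne j$, we have $d_a(H_k,H_j)>2\varepsilon$ at more than $2M$ sites $a$. Run the method of Section 2.5 on $\mathcal L(\rho,\omega)$ with $\rho=\omega\varepsilon^{2K}/(3\cdot8^K\Lambda^{M+2K})$. It uses*
$$n=\Lambda^{O(KM)}\,\omega^{-O(K)}\varepsilon^{-O(K^2)}\log(p/\delta)$$
*observations and time $(p\Lambda/(\varepsilon\omega))^{\mathrm{poly}(K,\Delta)}\log(1/\delta)$. With probability at least $1-\delta$, after relabeling:*

1. *$d_a(\hat H_k,H_k)\le\varepsilon$ for all $k$ and $a$.*
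2. *If every nonzero true coefficient exceeds $2\varepsilon$ in absolute value, then thresholding the estimates at $\varepsilon$ recovers the support and signs of every $H_k$.*

Theorem 1 places no condition on the weights, the distances between components, or the decay of correlations. For fixed $K$ and $\Delta$, it remains polynomial when $\lambda=O(\log p)$. Some growth of the exponent with $K$ appears necessary. Chen and Moitra (2019) prove a $p^{\Omega(\sqrt K)}$ statistical query lower bound already for product components, at an accuracy depending only on $K$.

Theorem 2 has the same logarithmic dependence on $p$ as the results for one network. It needs no isolated variable and no rank condition, and the number of sites at which components must differ does not grow with $p$. The method of Anandkumar et al. (2012), when its assumptions hold, has a better dependence on $K$.

Both theorems are proved in the supplementary material below. The only outside result used is Hoeffding's inequality.

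## 4 Examples

*Hidden hubs.* Consider an Ising model with $r$ hidden spins of arbitrary degree. Suppose that each visible spin has at most $\Delta-1$ visible neighbors, and that its field and interactions have absolute sum at most $\lambda$. Conditioning on the hidden spins gives (1) with $K=2^r$. The visible distribution is therefore learnable in polynomial time for fixed $r$ and $\Delta$, with no sign or incoherence condition.

*Unidentifiable networks.* The equal mixture of $P_{x_1x_2}$ and $P_{-x_1x_2}$ is uniform. Some condition is thus needed in Theorem 2, although Theorem 1 still applies.

*Invisible proportions.* Take $H_1=\sum_ax_a$ and $H_2=-H_1$. Changing $c_1-c_2$ by a constant has an exponentially small effect on the expected loss. Score-based criteria are known to be blind to mixing proportions in this way (Wenliang and Kanagawa, 2020). Normalizing the selected $F$ can therefore give a poor estimate. Lemma 3 shows that the averaging step in (4) always repairs it.

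## 5 Discussion

We have shown that mixtures of a fixed number of sparse binary networks are learnable in polynomial time, with no identifiability assumption. A few response variables either separate a subgroup from the target or show that the two may be pooled.

The result is theoretical. The exponents are large, and we report no numerical study. The output is a set of parameters, and sampling from it may be hard at low temperature. Bounded degree is used to enumerate the responses' neighborhoods. We do not know whether Theorem 1 extends to dense models that satisfy only the bound $\lambda$, as it does for $K=1$.

## Supplementary material

We use three elementary facts.

**(F1)** Let $F$ be a positive combination of functions $e^H$ with $H\in\mathcal H$. Changing one spin changes $F$ by a factor of at most $e^{2\lambda}$. Hence, under the distribution proportional to $F$, every configuration on a set $U$ has probability at least $\Lambda^{-|U|}$, given any event on the other sites.

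**(F2)** For $s,t\in[-\lambda,\lambda]$, we have $|s-t|/\Lambda\le|\tanh s-\tanh t|\le|s-t|$.

**(F3)** Changing spin $a$ changes $H-H'$ by at most $2d_a(H,H')$. Also $|\theta_T-\theta'_T|\le d_a(H,H')$ for $a\in T$, since Fourier coefficients are bounded by the supremum norm.

In the union of the graphs of at most $2K$ members of $\mathcal H$, a ball of radius two has at most $B$ sites. We call sites *spread* if their pairwise distances in this union are at least three. Spread sites have disjoint closed neighborhoods, and under each of the models they are independent given all other sites.

### S1 Existence of a supervising weight

**Lemma 1.** *Let $H_1,\dots,H_J\in\mathcal H$ with $J\le2K$, and let $0<\tau\le1$. There are a set $C\subseteq\{1,\dots,J\}$ containing $1$, and a weight (2) with $|U|\le M$ and $|A|<J$, such that:*

(a) *For every $j$,*
$$E_{H_j}[\varphi\mid x_{-A}]=\alpha_jI\{x_{U\setminus A}=\sigma\},$$
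*where $\alpha_j=0$ for $j\notin C$ and $\alpha_j\ge\alpha(\tau)$ for $j\in C$.*

(b) *$d_b(H_j,H_1)\le\tau$ for all $j\in C$ and $b\notin U\setminus A$.*

*Proof.* We maintain a set $C$, a set $S$ of sites and a level $t$, with the invariant
$$d_b(H_j,H_1)\le t\qquad\text{for } j\in C,\ b\notin S .$$
Start with $C=\{1\}$, $S=\emptyset$ and $t=2^{-J}\tau$.

In one pass, go through the indices $l\notin C$. For each, pick a site $a_l$ with $d_{a_l}(H_l,H_1)>2t$ that lies outside $S$ and outside the radius-two balls around the sites already picked in this pass. If this is impossible for some $l$, add those balls to $S$, add $l$ to $C$, double $t$, and start a new pass. The invariant is preserved.

At most $J-1$ passes fail. The procedure therefore ends with $2^{-J}\tau\le t\le\tau$ and a spread set $A=\{a_l:l\notin C\}$ disjoint from $S$. Let $U$ consist of $S$, $A$ and the neighbors of $A$. Then $|U|\le J^2B\le M$, and the invariant gives (b).

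For each $a=a_l$, choose $\sigma$ on the neighbors of $a$ so that $|h_{1,a}(\sigma)-h_{l,a}(\sigma)|>2t$. These neighborhoods are disjoint, so the choices are compatible. Extend $\sigma$ arbitrarily to $U\setminus A$. Put
$$m_a=\tanh h_{l,a}(\sigma),\qquad s_a=\operatorname{sign}\big(h_{1,a}(\sigma)-h_{l,a}(\sigma)\big).$$
Conditional independence gives the formula in (a), with
$$\alpha_j=\prod_{a\in A}s_a\big(\tanh h_{j,a}(\sigma)-m_a\big).$$
If $j\notin C$, the factor at $a_j$ vanishes. If $j\in C$, the invariant gives $s_a(h_{j,a}(\sigma)-h_{l,a}(\sigma))>t$ for each $a=a_l$. By (F2), each factor is at least $t/\Lambda$, so $\alpha_j\ge\alpha(\tau)$. ∎

### S2 The list contains every subgroup of nonnegligible weight

**Lemma 2.** *From $\Lambda^{O(M)}\rho^{-O(K)}\omega^{-2}\log(p/\delta)$ observations, the following holds with probability at least $1-\delta/2$. For every $k$ with $\pi_k\ge\omega$, the list $\mathcal L(\rho,\omega)$ contains some $\hat H$ with $\max_ad_a(\hat H,H_k)\le\rho$. The size of the list, and the time per observation needed to build it, are $(p\Lambda/(\rho\omega))^{\mathrm{poly}(K,\Delta)}$.*

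*Proof.* The size and time bounds follow by counting. We have
$$|\mathcal R_b|\le(p+1)^\Delta2^{\Delta^2}(2\lambda\Delta/\tau+1)^\Delta .$$
At most $(3p+1)^M(4/\zeta+2)^K$ weights are tried, and at most $M(\Delta+1)$ fields are enumerated for each.

Fix $k$ with $\pi_k\ge\omega$. Apply Lemma 1 to the $K$ true Hamiltonians, with $H_k$ in the first position and $\tau$ as in Section 2.3. Define a probability distribution on pairs $(j,x)$ by
$$\nu(j,x)=Z^{-1}\pi_j\alpha_jP_{H_j}(x)\,I\{x_{U\setminus A}=\sigma\}.$$
It is supported on $j\in C$, and (F1) gives $Z\ge Z_0$.

Let $b\notin U$, and let $u\in\mathcal R_b$ involve no site of $U$. Apply Lemma 1(a), and then condition on $x_{-b}$ within each subgroup. This gives
$$L_b(u):=E_P\big[\varphi\,(x_b-\tanh u)^2\big]=Z\,E_\nu(\tanh h_{j,b}-\tanh u)^2+\text{const}, \tag{6}$$
where the constant does not depend on $u$.

Round each $m_a$ toward zero to a multiple of $\zeta$. The resulting weight $\tilde\varphi$ is among those tried. Since $\|\tilde\varphi-\varphi\|_\infty\le K2^K\zeta$, replacing $\varphi$ by $\tilde\varphi$ changes $L_b(u)$ by at most $Z_0\tau^2/2$.

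The summands in the empirical loss are bounded by $4\cdot2^K$. By Hoeffding's inequality, $O(4^KZ_0^{-2}\tau^{-4}\log(Kp\max_b|\mathcal R_b|/\delta))$ observations make the sampling error at most $Z_0\tau^2/2$ for all $k$, $b$ and $u$, with probability at least $1-\delta/2$. This is within the stated sample size. On this event, the empirical loss for $\tilde\varphi$ is within $Z\tau^2$ of $L_b(u)$.

Let $V$ consist of $U$ and its neighbors in the graph of $H_k$, so that $|V|\le M(\Delta+1)$. Rounding the coefficients of $h_{k,b}$ toward zero gives $u_b^\circ\in\mathcal R_b$ with $\|u_b^\circ-h_{k,b}\|_\infty\le\tau$. For $b\in V$, the enumeration includes the choice $u_b=u_b^\circ$.

For $b\notin V$, the polynomial $u_b^\circ$ involves no site of $U$, so it competes in step 1. By (6) and Lemma 1(b),
$$E_\nu(\tanh h_{j,b}-\tanh\hat u_b)^2\le(2\tau)^2+2\tau^2 .$$
A second use of Lemma 1(b) gives
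$$\|\tanh h_{k,b}-\tanh\hat u_b\|_{L^2(\nu)}\le(\sqrt6+1)\tau\le4\tau .$$
This difference depends on at most $2\Delta$ sites, all outside $U$. By (F1), each configuration of these sites has $\nu$-probability at least $\Lambda^{-2\Delta}$. With (F2), we obtain
$$\|h_{k,b}-\hat u_b\|_\infty\le4\Lambda^{\Delta+1}\tau=\rho/(2\Delta).$$

Thus every $\tilde\theta_T$ is within $\rho/(2\Delta)$ of the true coefficient $\theta_T$. After soft-thresholding, $|\hat\theta_T|\le|\theta_T|$ and $|\hat\theta_T-\theta_T|\le\rho/\Delta$. The first inequality gives $\hat H\in\mathcal H$. Each site lies in at most $\Delta$ true monomials, so the second gives $d_a(\hat H,H_k)\le\rho$. ∎

### S3 Proof of Theorem 1

The excess risk of $F$ is
$$\mathcal E(F)=E_P\,\ell(F;x)-E_P\,\ell(P;x)=\sum_aE_P(m_{P,a}-m_{F,a})^2 .$$
The next lemma turns this local quantity into a global bound, without any mixing assumption.

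**Lemma 3.** *Let $F=\sum_lf_l$ have at most $K$ terms $f_l=\exp(c_l+H'_l)$, with $H'_l\in\mathcal H$. Put $v_l=E_P[f_l/F]$. If $\mathcal E(F)\le\eta^2$, with $\eta$ as in (3), then*
$$d_{\mathrm{TV}}\Big(P,\sum_lv_lP_{H'_l}\Big)\le\varepsilon/2 .$$

*Proof.* Write $G=P/F$ and fix one term $f=f_l$. We show that $G$ is nearly constant when weighted by $f$.

Apply Lemma 1 at level $\tau_0$ to all the Hamiltonians of $F$ and $P$, with $H'_l$ in the first position. Write $x=(z,y)$, where $z=x_U$, and set
$$\bar G(y)=\frac{\sum_zP(z,y)}{\sum_zF(z,y)},\qquad D=\sum_x|P(x)-\bar G(y)F(x)| .$$

*Step 1: $D\le\Lambda^{4M}\eta$.* Let $o(y)$ be the maximum minus the minimum of $\log G(z,y)$ over $z$. By (F1), $o(y)\le4\lambda M$. Since $\bar G(y)$ is a weighted average of the values $G(z,y)$,
$$D=E_P\big|1-\bar G(y)/G(x)\big|\le E_P\big(e^{o(y)}-1\big)\le\Lambda^{2M}E_P\,o(y).$$
Changing spin $a$ changes $\log G$ by $2|\operatorname{artanh}m_{P,a}-\operatorname{artanh}m_{F,a}|$ in absolute value. Both inverse hyperbolic tangents lie in $[-\lambda,\lambda]$, so (F2) gives
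$$o(y)\le2\Lambda\sum_{a\in U}\max_z|m_{P,a}-m_{F,a}|(z,y).$$
By (F1), the expectation of each maximum is at most $\Lambda^ME_P|m_{P,a}-m_{F,a}|\le\Lambda^M\eta$. Hence $D\le2M\Lambda^{3M+1}\eta\le\Lambda^{4M}\eta$.

*Step 2: isolating $f$.* Let $g_j$ range over the terms of $F$ and the terms $\pi_kP_{H_k}$ of $P$. Let $\bar g_j(y)$ be the sum of $g_j(z,y)$ over those $z$ with $z_{U\setminus A}=\sigma$, and define $\bar f$ likewise. Lemma 1(a) gives $\sum_z\varphi(z)g_j(z,y)=\alpha_j\bar g_j(y)$. Since $|\varphi|\le4^K$,
$$\sum_y\Big|\sum_{j\text{ in }P}\alpha_j\bar g_j(y)-\bar G(y)\sum_{j\text{ in }F}\alpha_j\bar g_j(y)\Big|\le4^KD. \tag{7}$$

Only indices $j\in C$ contribute. For such $j$, Lemma 1(b) and (F3) show that its Hamiltonian minus $H'_l$ varies by at most $2p\tau_0$ on the set $\{x_{U\setminus A}=\sigma\}$. So there is a constant $\kappa_j\ge0$ with
$$e^{-p\tau_0}\kappa_j\bar f\le\bar g_j\le e^{p\tau_0}\kappa_j\bar f ,$$
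and we take $\kappa_j=1$ for $f$ itself.

All $\alpha_j$ are nonnegative. The two inner sums in (7) therefore equal $\beta_P\bar f(y)e^{s(y)}$ and $\beta_F\bar f(y)e^{t(y)}$, for constants $\beta_P\ge0$ and $\beta_F\ge\alpha(\tau_0)$ and functions with $|s|,|t|\le p\tau_0\le1/8$. With $\gamma=\beta_P/\beta_F$, inequality (7) yields
$$\sum_y\bar f\,\big|\gamma e^{s-t}-\bar G\big|\le\frac{2\cdot4^KD}{\alpha(\tau_0)} .$$

Put $X=\sum_y\bar f\,|\gamma-\bar G|$. Because $f\le F$, we have $\sum_y\bar f\bar G\le1$, and so $\gamma\sum_y\bar f\le1+X$. Also $|e^{s-t}-1|\le4p\tau_0\le1/2$. It follows that
$$X\le\frac{2\cdot4^KD}{\alpha(\tau_0)}+4p\tau_0(1+X),\qquad\text{hence}\qquad X\le\frac{4^{K+1}D}{\alpha(\tau_0)}+8p\tau_0 .$$

*Step 3: conclusion.* By (F1), $\sum_zf(z,y)\le\Lambda^M\bar f(y)$. Since $f\le F$, we also have $\sum_xf\,|G-\bar G|\le D$. Step 1 and the choices in (3) now give
$$\sum_xf(x)\,|G(x)-\gamma|\le\Lambda^MX+D\le\frac{\varepsilon}{8K}+\frac{\varepsilon}{4K}+\frac{\varepsilon}{8K}=\frac{\varepsilon}{2K}.$$

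As $v_l=\sum_xGf$, this implies $|v_l-\gamma\sum_xf|\le\varepsilon/(2K)$. Therefore $\|Gf_l-v_lP_{H'_l}\|_1\le\varepsilon/K$. Finally $\sum_lGf_l=P$, so summing over $l$ gives $\|P-\sum_lv_lP_{H'_l}\|_1\le\varepsilon$. ∎

*Proof of Theorem 1.* Assume the event of Lemma 2. We first show that $\mathcal F$ contains a function of small excess risk.

Let $P^\circ$ be the sum of those terms of (1) with $\pi_k\ge\omega$. There is at least one, since $\omega\le1/K$. Each such term equals $\exp(c_k+H_k)$ for some $|c_k|\le p(\lambda+1)+\log(1/\omega)$. Round $c_k$ toward zero to a multiple of $\rho$, and replace $H_k$ by its approximation $\hat H_k$ from the list. Call the resulting sum $F^\circ\in\mathcal F$.

The difference $\hat H_k-H_k$ has no constant term, so (F3) gives $\|\hat H_k-H_k\|_\infty\le2p\rho$. Hence $|\log F^\circ-\log P^\circ|\le3p\rho$, and so $|m_{F^\circ,a}-m_{P^\circ,a}|\le3p\rho$.

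Next, $|m_{P,a}-m_{P^\circ,a}|$ is at most twice the posterior probability, given $x_{-a}$, of an omitted subgroup. That probability has mean at most $K\omega$, so $E_P(m_{P,a}-m_{P^\circ,a})^2\le4K\omega$. Combining the two bounds,
$$\mathcal E(F^\circ)\le18p^3\rho^2+8Kp\omega\le\eta^2/2 .$$

The loss lies in $[0,4p]$. By Hoeffding's inequality, $O(p^2\eta^{-4}\log(K|\mathcal F|/\delta))$ fresh observations suffice for the following, with probability at least $1-\delta/2$. For all $F\in\mathcal F$, the empirical loss is within $\eta^2/4$ of its mean, and each $\hat E[f_l/F]$ is within $\varepsilon/K$ of its mean.

The selected $F$ then has $\mathcal E(F)\le\eta^2$, and Lemma 3 applies. Replacing $v_l$ by $\hat\pi_l$ adds at most $\varepsilon/2$ to the total variation error.

By (3), both $1/\eta$ and $1/\rho=1/\omega$ are at most $(p/\varepsilon)^{O(K)}\Lambda^{O(KM)}$. Also $|\mathcal F|\le(p\Lambda/\varepsilon)^{\mathrm{poly}(K,\Delta)}$. Substituting these bounds into Lemma 2 and the preceding sample size gives the stated complexity. ∎

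### S4 Proof of Theorem 2

Assume the event of Lemma 2, and write $\mathcal L$ for the list. At most $|\mathcal L|^Kp^K(2p+1)^M$ functions appear in the scores (5), each bounded by $2^K$. With $\rho^{-2}\,\mathrm{poly}(K,\Delta)\log(p\Lambda/(\rho\omega\delta))$ fresh observations, all their averages are within $2^K\rho$ of their means, with probability at least $1-\delta/2$. Together with Lemma 2, this gives the stated sample size and running time.

Consider the tuple of approximations supplied by Lemma 2, and a term of its score. Under subgroup $l$, condition on $x_{-a_l}$. By admissibility, only the $l$th factor depends on $x_{a_l}$, and its conditional mean is at most $\rho$ in absolute value. So this tuple has population score at most $2^K\rho$. The selected tuple $(\hat H_1,\dots,\hat H_K)$ therefore has population score at most $3\cdot2^K\rho$.

Work in the union of the graphs of the true and selected Hamiltonians. We claim that, for every $k$ and every spread sequence $a_1,\dots,a_K$,
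$$\prod_{l=1}^Kd_{a_l}(\hat H_l,H_k)\le\varepsilon^K. \tag{8}$$

To see this, choose for each $j\ne k$ a site $b_j$ with $d_{b_j}(H_k,H_j)>2\varepsilon$, keeping all $2K-1$ sites spread. This can be done greedily, because the earlier choices exclude at most $2KB\le M$ sites. On the union $W$ of their neighborhoods, choose $\sigma$ to attain the maxima defining each $d_{a_l}(\hat H_l,H_k)$ and each $d_{b_j}(H_k,H_j)$. Put
$$\psi(x)=I\{x_W=\sigma\}\prod_{j\ne k}\big(x_{b_j}-\tanh h_{j,b_j}(\sigma)\big)\prod_{l=1}^K\big(x_{a_l}-\tanh\hat h_{l,a_l}(x)\big).$$

Splitting over the values of the $x_{b_j}$ writes $\psi$ as a combination of at most $2^K$ functions from (5), with coefficients at most $2^K$ in absolute value. Hence $|E_P\psi|\le3\cdot8^K\rho$.

On the other hand, conditional independence shows that every subgroup $j\ne k$ contributes zero to $E_P\psi$. By (F1) and (F2), the contribution of subgroup $k$ has absolute value at least
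$$\omega\,\Lambda^{-M}\,\Lambda^{-2K}\,\varepsilon^{K-1}\prod_ld_{a_l}(\hat H_l,H_k).$$
The choice of $\rho$ now gives (8).

For each $k$, some $\hat H_l$ satisfies $d_a(\hat H_l,H_k)\le\varepsilon$ outside at most $M$ sites. Otherwise, a greedy choice of spread sites would violate (8). Two true Hamiltonians cannot be matched in this way to the same $\hat H_l$, since they would then be within $2\varepsilon$ of each other outside $2M$ sites. We may therefore relabel so that $\hat H_k$ is matched to $H_k$.

Now fix any $k$ and any site $a$. For $l\ne k$, the separation assumption and the triangle inequality give more than $M$ sites $b$ with $d_b(\hat H_l,H_k)>\varepsilon$. So $a_k=a$ extends greedily to a spread sequence in which every other factor of (8) exceeds $\varepsilon$. Thus $d_a(\hat H_k,H_k)\le\varepsilon$, which proves part 1. Part 2 follows from (F3). ∎

## References

Abbeel, P., Koller, D. and Ng, A. Y. (2006). Learning factor graphs in polynomial time and sample complexity. *Journal of Machine Learning Research* 7.

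Anandkumar, A., Hsu, D., Huang, F. and Kakade, S. M. (2012). Learning high-dimensional mixtures of graphical models. arXiv:1203.0697.

Besag, J. (1975). Statistical analysis of non-lattice data. *The Statistician* 24.

Bresler, G. (2015). Efficiently learning Ising models on arbitrary graphs. *STOC*.

Bresler, G., Mossel, E. and Sly, A. (2013). Reconstruction of Markov random fields from samples: some observations and algorithms. *SIAM Journal on Computing* 42.

Cao, Y., Qi, H. and Wang, H. (2026). Learning mixtures of linear regressions in polynomial time. arXiv:2612.50967.

Chen, S. and Moitra, A. (2019). Beyond the low-degree algorithm: mixtures of subcubes and their applications. *STOC*.

Diakonikolas, I. and Kane, D. M. (2025). Implicit high-order moment tensor estimation and learning latent variable models. *FOCS*.

Feldman, J., O'Donnell, R. and Servedio, R. A. (2008). Learning mixtures of product distributions over discrete domains. *SIAM Journal on Computing* 37.

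Gordon, S. L., Mazaheri, B., Rabani, Y. and Schulman, L. J. (2023). Causal inference despite limited global confounding via mixture models. *CLeaR*.

Hyvärinen, A. (2007). Some extensions of score matching. *Computational Statistics & Data Analysis* 51.

Klivans, A. and Meka, R. (2017). Learning graphical models using multiplicative weights. *FOCS*.

Liu, A. and Moitra, A. (2021). Settling the robust learnability of mixtures of Gaussians. *STOC*.

Mazaheri, B., Gordon, S., Rabani, Y. and Schulman, L. (2023). Causal discovery under latent class confounding. arXiv:2311.07454.

Meilă, M. and Jordan, M. I. (2000). Learning with mixtures of trees. *Journal of Machine Learning Research* 1.

Moitra, A. and Valiant, G. (2010). Settling the polynomial learnability of mixtures of Gaussians. *FOCS*.

Qin, X., Liu, X., Ma, S. and Wu, M. (2024). Supervised Bayesian joint graphical model for simultaneous network estimation and subgroup identification. arXiv:2403.19994.

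Sly, A. and Sun, N. (2014). Counting in two-spin models on $d$-regular graphs. *Annals of Probability* 42.

Wenliang, L. K. and Kanagawa, H. (2020). Blindness of score-based methods to isolated components and mixing proportions. arXiv:2008.10087.
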